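\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\f}{\mathbf f}
\newcommand{\ga}{\gamma}
\newcommand{\tg}{\tilde\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\lr}[1]{\langle #1\rangle}

\begin{document}

\title[Thermal conductivity of open anharmonic chains]{Square-root divergence of the thermal conductivity for anharmonic chains with noise between two heat baths}
\author{Claude}
\date{Autonomous unpublished manuscript}

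\begin{abstract}
We consider a chain of $N$ anharmonic oscillators moving in $\R^d$, with random exchanges of momenta between neighbors and a Langevin bath at each end. We study the thermal conductivity $\kappa_N$ given by the Green--Kubo formula of the open system, and prove that $\kappa_N=N^{1/2+o(1)}$ in two situations. The first is an even potential at zero tension, which includes the FPUT-$\beta$ chain. The second is a stretched chain with central forces in dimension $d\ge2$ whose longitudinal and transverse sound speeds differ. The anharmonicity, the temperature and the strength of the noise are arbitrary and fixed, and the potential need not be convex. We also prove local equilibrium at the level of linear response, with a temperature profile that has no jump at the baths.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and summary}
A chain of $N$ particles whose ends are held at slightly different temperatures carries a flow of heat. Let $\cJ_N$ be this flow per unit temperature difference. Fourier's law asserts that $\kappa_N=N\cJ_N$ has a finite limit. For chains which conserve momentum, simulations show instead that $\kappa_N$ grows like a power of $N$ \cite{LLP,LLP2}.

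The value of the exponent has been debated for a long time. Nonlinear fluctuating hydrodynamics \cite{vB,Sp} predicts $1/3$ for a generic chain moving on a line, and $1/2$ for an even potential at zero tension. For the deterministic FPUT-$\beta$ chain, which belongs to the second class, simulations have given values between $1/3$ and $2/5$ \cite{LLP,MDN}. For chains which also move transversally, as real ones do, the picture is less clear. Wang and Li \cite{WL} obtained $1/3$ for a model with bending energy. Barreto, Carusela and Monastra \cite{BCM} studied a stretched chain with central forces. They found diffusive transverse sound modes and a heat mode lying between the two classes, numerically closer to that of $1/3$. The mode-coupling rules of \cite{Sp,PSSS} suggest that the diffusive modes should eventually dominate, which would give $1/2$.

Rigorous work usually adds random exchanges of momenta, which respect the conservation laws. For the closed harmonic chain with such a noise, the Green--Kubo integral grows like $t^{1/2}$, and an upper bound of this order is known for anharmonic chains \cite{BBO}. For the open harmonic chain, Lepri, Mej\'ia-Monasterio and Politi \cite{LMP} derived $\kappa_N\sim N^{1/2}$ by a formal expansion of the covariance equations. Komorowski and Olla \cite{KO} proved a fractional heat equation for the open harmonic chain, and an upper bound of order $N^{-1/2}$ on its time-averaged current. For nonlinear forces, the known results on superdiffusion concern systems without baths. They give unmatched bounds for an exponential interaction \cite{BG}, or assume that the anharmonicity vanishes in the scaling limit \cite{BGJS,HO}. The nonlinear chain between two baths appears among the open questions of \cite[Section 6]{Be}.

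In this paper we prove $\kappa_N=N^{1/2+o(1)}$, both at zero tension and for stretched chains with transverse motion. To our knowledge, this is the first determination of an anomalous exponent for an open chain at fixed anharmonicity.

In Section \ref{sec:response} we reduce the result to bounds in which the entropy production $\cJ_N$ controls, up to a factor $N^\ve$, the squared $H^{3/4}$ seminorm of the temperature profile and the squared $H^{1/4}$ seminorm of the current profile. The first bound gives the lower estimate on $\cJ_N$, and the second the upper one. The use of entropy production goes back to \cite{BO}, and square sums of covariances play a similar role in \cite{KO}.

For a harmonic chain the covariances solve a closed equation. Here correlations of all orders are coupled. In Section \ref{sec:corr} we show that the entropy production controls the gradients of all of them, although the noise does not act on positions. We deduce a second-order Boltzmann--Gibbs principle. Such principles were introduced in \cite{GJ}, and one was obtained for weakly anharmonic chains in \cite{HO}. Our identification of the conserved quantities is a linear relative of that in \cite{FFL}.

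In Section \ref{sec:hier} we study the hierarchy satisfied by the correlations of the normal modes. As in the resolvent method of \cite{LQSY}, each order is estimated through higher ones. Every step reduces the exponent of the bound by a fixed factor, so finitely many steps reach any $N^\ve$ and no closure assumption is needed. We use the Hilbert transform as a multiplier, as in \cite{Ka}, and exploit differences of velocities in the spirit of averaging lemmas \cite{GLPS}.

\subsection{Model and main result}
Let $d\ge1$, and let $\cF$ be the set of smooth functions on $\R^d$ which, together with all their derivatives, are polynomially bounded. The potential $V\in\cF$ depends only on $|r|$, has a Hessian bounded below, and satisfies $r\cdot\pa V(r)/|r|\to\infty$ as $|r|\to\infty$. If $d\ge2$, we assume that $V$ is not quadratic. Examples are $|r|^2/2+\beta|r|^4$ with $\beta>0$, and $(|r|^2-1)^2$. Components of vectors carry upper indices $\nu,\nu'$. For a tension $\tau\ge0$, put
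\[
V_\tau(r)=V(r)-\tau r^1,\qquad F=\pa V_\tau .
\]

The variables are the momenta $p_1,\dots,p_N\in\R^d$ and the stretches $r_1,\dots,r_{N-1}\in\R^d$, where $r_x$ joins particles $x$ and $x+1$. Let $T_x$ exchange $p_x$ and $p_{x+1}$, and let
\[
A_x=(p_{x+1}-p_x)\cdot\pa_{r_x}+F(r_x)\cdot(\pa_{p_x}-\pa_{p_{x+1}}).
\]
For fixed $\ga,\tg>0$, the generator is
\[
L=\sum_{x=1}^{N-1}\big(A_x+\ga(T_x-1)\big)+\tg\sum_{x\in\{1,N\}}(\pa_{p_x}-p_x)\cdot\pa_{p_x}.
\]
Thus the two ends are pulled apart by the force $\tau$ and attached to baths at temperature $1$. Any other temperature reduces to this one by rescaling $p,r,V$ and $\tau$. The product measure $\mu$ with marginals proportional to $e^{-|p|^2/2}dp$ and $e^{-V_\tau(r)}dr$ is stationary. We write $\lr{\cdot,\cdot}$ for its scalar product and $\mathbb E$ for the expectation of the stationary process.

The mean rate at which energy enters the bath at $x\in\{1,N\}$ is the expectation of $B_x=\tg(|p_x|^2-d)$. Raising the left temperature by $\delta$ adds $\delta\tg\,\pa_{p_1}\!\cdot\pa_{p_1}$ to $L$. The first-order response of an observable $h$ is given by the Green--Kubo formula of the open system (cf.\ \cite{KDN}), which we take as the definition:
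\begin{equation}\label{GK}
\lr{h}'_N=\lim_{\la\downarrow0}\int_0^\infty e^{-\la t}\,\mathbb E[B_1(0)h(t)]\,dt,\qquad
\cJ_N=\lr{B_N}'_N,\qquad \kappa_N=N\cJ_N .
\end{equation}
The limit exists for every $h\in L^2(\mu)$ by Lemma \ref{lem:xi}.

Let $\phi^0$ be the function $|p|^2/2+V_\tau(r)$ minus its mean. Put $\tilde r^\nu=r^\nu-\mu(r^\nu)-\eta_\nu\phi^0$, with the constant $\eta_\nu$ chosen so that $\tilde r^\nu\perp\phi^0$. The sound speeds are $c_\nu=\|\tilde r^\nu\|^{-1}$. For $\tau>0$, $c_1$ is the longitudinal speed and $c_2=\dots=c_d$ is the transverse one. Throughout the paper we assume one of the following:
\[
\text{(I)}\quad \tau=0,\ d\ge1;\qquad\qquad \text{(II)}\quad \tau>0,\ d\ge2,\ c_1\neq c_2 .
\]

Our main result is the following.
\begin{thm}\label{mr1}
For every $\ve>0$ and all sufficiently large $N$,
\[
N^{1/2-\ve}\le\kappa_N\le N^{1/2+\ve}.
\]
\end{thm}

\begin{rem}\label{rem:generic}
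If $V(r)/|r|^2\to\infty$, then $c_1\ne c_2$ for all $\tau$ outside a discrete subset of $(0,\infty)$. Indeed, both speeds are real analytic in $\tau$. Let $\ell(\tau)=\mu(r^1)$. Rotation invariance gives $c_2^{-2}=\mu((r^2)^2)=\ell/\tau$, while $c_1^{-2}\le\operatorname{Var}(r^1)=\ell'$. If the speeds agreed identically, $\ell/\tau$ would be positive and nondecreasing. This contradicts $\log\int e^{-V_\tau}dr=o(\tau^2)$.
\end{rem}

Next we consider the temperature profile $\Theta_N(x)=\lr{|p_x|^2/d}'_N$, completed by the values $\Theta_N(0)=1$ and $\Theta_N(N+1)=0$ of the baths. For a polynomial $h$ in finitely many coordinates, let $h_x$ be its translate by $x$. The derivative of its equilibrium mean with respect to the temperature is $h'=\sum_y\lr{h,\phi^0_y}$.

\begin{thm}\label{mr2}
For every $\ve>0$ and every such $h$ there is a constant $C$ such that, for all large $N$,
\begin{gather*}
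|\Theta_N(x)-\Theta_N(y)|\le CN^\ve\Big(\frac{|x-y|}N\Big)^{1/4}\qquad(0\le x,y\le N+1),\\
|\lr{h_x}'_N-h'\,\Theta_N(x)|\le CN^{-1/4+\ve}.
\end{gather*}
The second bound holds for all $1\le x\le N$ for which $h_x$ involves only variables of the chain.
\end{thm}

\begin{rem}
We do not treat a finite temperature difference or determine the factor $N^{o(1)}$. The case $d=1$, $\tau>0$, where the exponent $1/3$ is expected in general, is not covered.
\end{rem}

We write $a\lesssim b$ or $a=O(b)$ if $|a|\le Cb$ with $C$ independent of $N$ and of all positions and wave numbers. We write $a\prec b$ if $a\lesssim N^\ve b$ for every $\ve>0$. For a function $u$ on $\Z^n$, $\|u\|$ is its $\ell^2$ norm, and
\[
\nabla_iu(x)=u(x+\mathbf e_i)-u(x),\qquad\nabla_i^-u(x)=u(x)-u(x-\mathbf e_i),\qquad
\hat u(k)=\sum_xu(x)e^{-\mathrm ik\cdot x}.
\]
Wave numbers lie in $(-\pi,\pi]$ and are integrated with the normalized Lebesgue measure. We call $u$ \emph{negligible} if $\|u\|\prec1$, and write $u\approx u'$ if $u-u'$ is negligible.

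The paper is organized as follows. Section \ref{sec:response} deduces both theorems from Proposition \ref{key}, which is proved in Sections \ref{sec:corr} and \ref{sec:hier}. The appendices contain two auxiliary results.

\section{Linear response and entropy production}\label{sec:response}

We introduce the normal modes in Subsection \ref{ss:modes} and extend the linear response to the infinite lattice in Subsection \ref{ss:ext}. Subsection \ref{ss:key} states the key proposition and proves the theorems from it.

\subsection{Conserved quantities and normal modes}\label{ss:modes}
From now on $\mu$ is the product measure on $(r_x,p_x)_{x\in\Z}$. A local function is a smooth function of finitely many coordinates with polynomially bounded derivatives. Each $A_x$ is antisymmetric and each $T_x$ is symmetric. Put
\[
A=\sum_{x\in\Z}A_x,\qquad \cL=A+\ga\sum_{x\in\Z}(T_x-1).
\]
The \emph{modes} $\phi^a$ are the heat mode $\phi^0$, with velocity $v_0=0$, and the sound modes
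\[
\phi^{(\nu,s)}=p^\nu-sc_\nu\tilde r^\nu,\qquad v_{(\nu,s)}=sc_\nu\qquad(1\le\nu\le d,\ s=\pm1).
\]
These $2d+1$ functions of $(r,p)$ are orthogonal. Let $\Pi$ be the orthogonal projection onto their span. Integration by parts gives $F^\nu\perp\phi^0$ and $\Pi F^\nu=c_\nu^2\tilde r^\nu$.

The currents of $r_x$, $p_x$ and $\phi^0_x$ under $A$ are $-p_{x+1}$, $-F(r_x)$ and $j^0_x=-p_{x+1}\cdot F(r_x)$. By linearity they define $j^a_x$ with $A\phi^a_x=j^a_{x-1}-j^a_x$. Then
\begin{equation}\label{cons}
\cL\phi^a_x=J^a_{x-1}-J^a_x,\qquad J_x^a=j_x^a-\ga(T_x-1)\phi^a_x .
\end{equation}

Consider the reflection which reverses all components of every $r_x$ and $p_x$ in case (I), and their components $\nu\ge2$ in case (II). It preserves $\mu$ and commutes with $A$ and $T_x$. The terms \emph{even} and \emph{odd} refer to this reflection. The even modes are $\phi^0$ and, in case (II), $\phi^{(1,\pm1)}$. All other modes are odd. Our assumptions imply that
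\begin{equation}\label{nonres}
\text{an even mode shares its velocity with no other mode.}
\end{equation}

\subsection{Extension to the infinite lattice}\label{ss:ext}
The next lemma is proved in Appendix \ref{app:res}.

\begin{lem}\label{lem:xi}
The limit \eqref{GK} exists and equals $\lr{\xi,h}$, where $\xi$ is a centered function of the variables of the chain with $\|\xi\|\lesssim N^{C}$ for some constant $C$. For local functions $\Phi$ of these variables,
\begin{equation}\label{xieq}
\lr{\xi,L\Phi}=-\lr{B_1,\Phi}.
\end{equation}
Moreover, $\lr{\xi,J^0_x}=\cJ_N$ for $1\le x<N$, and
\begin{equation}\label{ep}
\frac\ga2\sum_{x=1}^{N-1}\|(T_x-1)\xi\|^2+\tg\|\pa_{p_1}\xi-p_1\|^2+\tg\|\pa_{p_N}\xi\|^2\le\cJ_N .
\end{equation}
\end{lem}

We represent the left bath by a long piece of chain in local equilibrium. Put $\chi_x=(1+x/N^3)_+$ and
\[
\tilde\xi=\xi+\sum_{x\le0}\chi_x\phi^0_x,\qquad E=\cJ_N+N^{-1},\qquad U(\Phi)=E^{-1/2}\lr{\tilde\xi,\Phi}.
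\]
Let $\Gamma=\{-N^3,0,N\}$.

\begin{lem}\label{lem:U}
{\rm(i)} $\sum_{x\in\Z}\|(T_x-1)\tilde\xi\|^2\lesssim E$.

{\rm(ii)} There are $Z_0,Z_1,Z_N$ of norm $O(1)$ in $L^2(\mu)$ such that, for all local $\Phi$,
\[
U(A\Phi)=\lr{Z_0,\Phi}+\lr{Z_1,\pa_{p_1}\Phi}+\lr{Z_N,\pa_{p_N}\Phi}-\ga\sum_{x=1}^{N-1}U((T_x-1)\Phi).
\]

{\rm(iii)} Let $\Phi$ be a product of $n$ centered local functions, supported in intervals at distance at least $2$ from each other and from $\Gamma$. Then $U(\cL\Phi)=0$, unless $n=1$ and the interval lies in $(-N^3,0)$. In that case $U(\cL\Phi)=-E^{-1/2}N^{-3}\sum_x\lr{j^0_x,\Phi}$.
\end{lem}

\begin{proof}
The bonds $x<0$ contribute $O(N^{-3})$ to (i). For the bond $0$ we have $(T_0-1)\tilde\xi=(T_0-1)(\xi-|p_1|^2/2)$. This term and that of the bond $N$ are bounded by the Gaussian Poincar\'e inequality and \eqref{ep}. The inner bonds appear in \eqref{ep}.

For the part $\sum_{x=1}^{N-1}A_x$ of $A$, we apply \eqref{xieq} to the conditional expectation of $\Phi$ given the chain. Since $\lr{B_1,\Phi}=\tg\lr{p_1,\pa_{p_1}\Phi}$, we obtain the last three terms of (ii), with $E^{1/2}Z_1=\tg(\pa_{p_1}\xi-p_1)$ and $E^{1/2}Z_N=\tg\pa_{p_N}\xi$. The remaining part of $A$ maps $\tilde\xi$ to
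\[
-F(r_0)\cdot(\pa_{p_1}\xi-p_1)+F(r_N)\cdot\pa_{p_N}\xi+\sum_{x<0}(\chi_{x+1}-\chi_x)j^0_x .
\]
Its norm is $O(E^{1/2})$, because $r_0$ and $r_N$ are independent of the chain and the $j^0_x$ are orthogonal. Antisymmetry gives (ii).

If all intervals in (iii) lie inside the chain, then $\cL\Phi=L\Phi$ and $\lr{B_1,\Phi}=0$. If one lies outside and $n\ge2$, then $\cL\Phi$ is a sum of products of $n$ independent centered factors, one of which is independent of the chain. Such products are orthogonal to $\tilde\xi$. For a single interval outside the chain, apply the adjoint of $\cL$ to $\sum_{x\le0}\chi_x\phi_x^0$ and use that $\chi$ is affine near the interval.
\end{proof}

\subsection{Temperature and current profiles}\label{ss:key}
Let $\theta(x)=U(\phi^0_x)/\|\phi^0\|^2$ and $\iota(x)=U(J^0_x)$ for $x\in\Z$. Both theorems follow from the next proposition.

\begin{prop}\label{key}
We have $\int|k|^{3/2}|\hat\theta|^2\prec1$ and $\int|k|^{1/2}|\hat\iota|^2\prec1$. For every polynomial $h$, $\sup_x|U(h_x)-h'\theta(x)|\prec1$.
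\end{prop}

\begin{proof}[Proof of Theorems \ref{mr1} and \ref{mr2}]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{holder}
|\theta(x)-\theta(y)|^2\prec\int|e^{\mathrm ik(x-y)}-1|^2|k|^{-3/2}\,dk\lesssim|x-y|^{1/2}.
\end{equation}
Since $\theta(0)=E^{-1/2}$ and $\theta(N+1)=0$, we get $E^{-1}\prec N^{1/2}$. Hence $E\le2\cJ_N$ for large $N$, and the lower bound in Theorem \ref{mr1} follows. Similarly,
\[
(N-1)\cJ_NE^{-1/2}=\sum_{x=1}^{N-1}\iota(x)\prec\Big(\int\min(N^2,k^{-2})|k|^{-1/2}dk\Big)^{1/2}\lesssim N^{3/4}.
\]
This gives $\cJ_N\prec N^{-1/2}$, which is the upper bound.

Now $E^{1/2}\prec N^{-1/4}$, so $|\lr{h_x}'_N-h'E^{1/2}\theta(x)|\prec N^{-1/4}$. For $h=|p_0|^2/d$ we have $h'=1$. Thus $|\Theta_N-E^{1/2}\theta|\prec N^{-1/4}$ on $[0,N+1]$. Together with \eqref{holder}, these bounds prove Theorem \ref{mr2}.
\end{proof}

\section{Correlation functions and the Boltzmann--Gibbs principle}\label{sec:corr}

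Subsection \ref{ss:corr} defines the correlation functions of $U$ and states two propositions about them. They are proved in the following two subsections.

\subsection{Correlation functions}\label{ss:corr}
An \emph{$r$-letter} is a centered function $f(r)$ with $f\in\cF$. A \emph{$p$-letter} is a centered polynomial $f(p)$. A \emph{word} is a sequence $\f=(f_1,\dots,f_n)$ of letters. Words do not depend on $N$, and constants may depend on the word.

A point $x\in\Z^n$ is \emph{admissible} if letters of the same type have different positions $x_i$. For such $x$, the \emph{monomial} $\f_x$ is the product of the $f_i$, each evaluated at $r_{x_i}$ or $p_{x_i}$ according to its type. The constants and the monomials span an algebra $\cA$ which is stable under $A$ and $T_x$.

For general $x$ we define an admissible point $x^\sharp$. For $i=1,\dots,n$ in turn, $x_i^\sharp$ is the first site $\ge x_i$ not already taken by a letter of the same type. Thus $0\le x_i^\sharp-x_i<n$. The correlation function of the word is
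\[
u[\f](x)=U(\f_{x^\sharp}),\qquad x\in\Z^n .
\]
It has finite support. If $n\ge2$, it vanishes outside $[-n,N]^n$.

\begin{lem}\label{lem:basic}
There is $C_0$ such that $\|u[\f]\|\lesssim N^{C_0}$ for every word. If $f_i$ is a $p$-letter, then $\|\nabla_iu[\f]\|\lesssim1$. Finally, $\sum_x|U(A\f_x)|^2\lesssim1$, where the sum is over admissible $x$.
\end{lem}

\begin{proof}
Monomials which involve different sets of coordinates are orthogonal. Hence $\sum_x|\lr{Z,\f_x}|^2\lesssim\|Z\|^2$ for all $Z\in L^2(\mu)$, and the same holds with $\pa_{p_1}\f_x$ or $\pa_{p_N}\f_x$ in place of $\f_x$. This gives the first claim. With Lemma \ref{lem:U}(i), it also gives $\sum_{x,y}|U((T_y-1)\f_x)|^2\lesssim1$. If $f_i$ is a $p$-letter, then $x^\sharp$ and $(x+\mathbf e_i)^\sharp$ are joined by boundedly many exchanges $T_y$, and the second claim follows. The third follows from Lemma \ref{lem:U}(ii), since at most $2n$ exchanges affect a given monomial.
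\end{proof}

The first proposition extends the gradient bound to $r$-letters. Put $w(k)=N^{-4}+|k|^2$.

\begin{prop}\label{prop:H1}
For every word, $\int w\,|\widehat{u[\f]}|^2\prec1$.
\end{prop}

We will often \emph{move} letters by a bounded distance. If $|y(x)-x|\lesssim1$, summation along paths gives
\begin{equation}\label{move}
\|u(y(\cdot))-u\|\lesssim\sum_i\|\nabla_iu\|,
\end{equation}
where only the letters which are moved enter the sum.

Restricting a function to $x_i=x_j$ amounts to integrating its Fourier transform over a \emph{fiber}. On the fiber the sum $k_{ij}=k_i+k_j\pmod{2\pi}$ and the other wave numbers are fixed, and $q=k_i$ is a coordinate. Write $k'$ for the $n-1$ fixed wave numbers. Since $w(k)\gtrsim w(k')+q^2$,
\begin{equation}\label{fiber}
\int\frac{dq}{w(k)}\lesssim w(k')^{-1/2}.\qquad\text{Also,}\qquad \iint\frac{dq\,dq'}{N^{-4}+q^2+q'^2}\lesssim\log N .
\end{equation}
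By Proposition \ref{prop:H1} and the Cauchy--Schwarz inequality, any function $t$ obtained from $u[\f]$ by identifying some positions satisfies
\begin{equation}\label{trace}
\int w^{1/2}|\hat t|^2\prec1 .
\end{equation}
If three positions are made equal, then $t$ is negligible.

Let $\mathcal R$ be the symmetric algebra over the direct sum of the two spaces of letters, with product $\odot$. The \emph{symbol} map $h\mapsto\bar h$ from $\cA$ to $\mathcal R$ is the linear map which forgets positions: $\bar1=1$ and $\overline{\f_x}=f_1\odot\dots\odot f_n$. The constant term of $\bar h$ is $\mu(h)$. For $s\in\mathcal R$, we write $s^{(1)}$ for the part of degree one, viewed as a function of $(r,p)$, and we put $\Pi s=\Pi s^{(1)}$. For example,
\begin{equation}\label{linear}
\bar J^a=\bar j^a,\qquad \Pi\bar j^a=v_a\phi^a .
\end{equation}

Let $s_1,\dots,s_n\in\mathcal R$ have no constant term. We define $u[s_1,\dots,s_n](x)$ by expanding into words and giving the position $x_i$ to all letters which come from $s_i$. By \eqref{move} and Proposition \ref{prop:H1}, the choice of expansion changes this function only negligibly. For the same reason, if $h^1,\dots,h^n\in\cA$ are centered, then
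\begin{equation}\label{K}
U\big(h^1_{x_1}\cdots h^n_{x_n}\big)\approx u[\bar h^1,\dots,\bar h^n](x)
\end{equation}
on the set of $x$ where the factors have disjoint supports.

Let $\cI$ be the ideal of $\mathcal R$ generated by the symbols $\overline{Ah}$, $h\in\cA$, and by all elements of degree three. The Boltzmann--Gibbs principle takes the following form.

\begin{prop}\label{prop:BG}
{\rm(i)} If some $s_i$ belongs to $\cI$, then $u[s_1,\dots,s_n]\approx0$.

{\rm(ii)} Every $s$ without constant term is congruent modulo $\cI$ to $\Pi s$ plus a linear combination of the $\phi^a\odot\phi^b$. If $s$ is even or odd, all these terms can be taken with the parity of $s$.
\end{prop}

\subsection{Proof of Proposition \ref{prop:H1}}
Let $H\ge1$ be a power of $N$ such that $\|\nabla_iu[\f]\|\lesssim H$ for all words and all $i$. By Lemma \ref{lem:basic}, we can start from $H=N^{C_0}$. We will show that $H$ can be replaced by $H^{11/12}$. Iteration then shows that all gradients are negligible. The bound $\|u[\f]\|^2\prec N^4$ follows from the discrete Poincar\'e inequality on $[-n,N]^n$ and, when $n=1$, from $|u[\f]|\lesssim N^{1/2}$ on $[-N^3,0]$.

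We say that a $p$-letter $i$ is \emph{tied} when $x_i-x_j$ is prescribed for some $j\ne i$. The one-dimensional inequality $\sup|g|^2\le2\|g\|\|\nabla g\|$, used in the variable $x_i$, gives
\begin{equation}\label{tied}
\|1_{\{x_i-x_j=s\}}\nabla_lu[\f]\|^2\le2\|\nabla_lu[\f]\|\,\|\nabla_l\nabla_iu[\f]\|\lesssim H
\end{equation}
for all $l$, uniformly in $s$. So a bounded move costs $O(H)$ in general, $O(H^{1/2})$ when a $p$-letter is tied, and $O(1)$ when only $p$-letters move.

Fix a component $\nu$. Put $D^*=F^\nu-\pa_{r^\nu}$, and write $D_z^*$ for this operator acting on $r_z$. Define
\[
\vartheta_z=p_z^\nu(p_{z+1}-p_z)+\mathbf e_\nu,\qquad \cD_z=D_z^*+\vartheta_z\cdot\pa_{r_z}.
\]
The components of $\vartheta_z$ are centered. For $\Phi$ independent of $p_z$, direct computation gives
\begin{equation}\label{comm}
\begin{split}
A(p_z^\nu\Phi)={}&(\cD_z-\cD_{z-1})\Phi+(p_z^\nu+p_{z-1}^\nu)(p_z-p_{z-1})\cdot\pa_{r_{z-1}}\Phi\\
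&+p_z^\nu\sum_{y\ne z-1,z}(p_{y+1}-p_y)\cdot\pa_{r_y}\Phi
+p_z^\nu\sum_y\big(F(r_y)-F(r_{y-1})\big)\cdot\pa_{p_y}\Phi .
\end{split}
\end{equation}
Below, every expression is expanded into monomials, a differentiated letter being a letter plus a constant. In each resulting family, the positions of the letters determine the variables of summation. The above $\ell^2$ bounds therefore apply.

\smallskip
\emph{Step 1: one exchange of stretches.} Let $f=D^*b$ with $b\in\cF$, and let $g$ be an $r$-letter or the constant $1$. Put
\[
b_0=b(r_0)g(r_1),\quad b_1=-g(r_0)b(r_1),\quad h=D_0^*b_0+D_1^*b_1=f(r_0)g(r_1)-g(r_0)f(r_1).
\]
Let $G$ be a monomial of a fixed, possibly empty, word, not involving $r_0,r_1$. In this step, norms are taken over the positions in $G$ and over all translates of the whole expression. Assume one of the following:
\begin{enumerate}
\item[(a)] $g$ is a letter;
\item[(b)] we keep only those $G$ which have an $r$-letter within a bounded distance of $0$;
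\item[(c)] $\mu(b)=0$.
\end{enumerate}
In each case, every monomial of $b_0G$ and $b_1G$ has an $r$-letter near $0$. We claim that
\begin{equation}\label{step1}
\|U(hG)\|\lesssim H^{5/6}.
\end{equation}

Let $R=\lceil H^{1/3}\rceil$. First discard the positions at which a $p$-letter of $G$ is within $R+3$ of the origin or within $2$ of another letter. By \eqref{tied}, they contribute $O((RH)^{1/2})$.

On the remaining positions, apply $U$ to \eqref{comm} with $\Phi=b_0G$ or $b_1G$, and with $1\le z\le R+1$. The left side is $O(1)$ by Lemma \ref{lem:basic}. The second and third terms on the right are differences produced by moving $p$-letters, so they are $O(1)$. The last term is produced by moving an $r$-letter, and $p_z^\nu$ is tied to the $r$-letter near $0$. Hence $\|U((\cD_z-\cD_{z-1})\Phi)\|\lesssim H^{1/2}$, uniformly in $z$. Telescoping and averaging, we obtain
\begin{equation}\label{tele}
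U\big((\cD_0b_0+\cD_1b_1)G\big)=\frac1R\sum_{z=2}^{R+1}U\big((b_0+b_1)\cD_zG\big)+O(RH^{1/2}).
\end{equation}

On the left we replace $\vartheta_1$ by $\vartheta_0$, at cost $O(1)$. The left side becomes
\[
U(hG)+U\big(\vartheta_0\cdot[\pa b(r_0)g(r_1)-g(r_0)\pa b(r_1)]G\big).
\]
The bracket is antisymmetric in $r_0,r_1$, and $\vartheta_0$ supplies a tied $p$-letter. So the second term is $O(H^{1/2})$.

On the right, $b_0+b_1$ is also antisymmetric in $r_0,r_1$. The part $\vartheta_z\cdot\pa_{r_z}G$ of $\cD_zG$ therefore contributes $O(H^{1/2})$ for each $z$. The part $D_z^*G$ is a monomial with a letter at $r_z$. Its contribution is $O(H)$ in the $\ell^2$ norm which includes the sum over $z$, so its average over $z$ is $O(R^{-1/2}H)$. Altogether $\|U(hG)\|\lesssim RH^{1/2}+R^{-1/2}H$, which is \eqref{step1}.

\smallskip
\emph{Step 2: reduction to the force.} By Lemma \ref{lem:stein}, every $r$-letter is a sum over $\nu$ of functions $D^*b$. Hence \eqref{step1} holds for all $r$-letters $f$ in cases (a) and (b).

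Let $f_i$ be an $r$-letter of a word of length $n$, and put $u=u[\f]$. Suppose that $x_i$ is within $2n$ of another $r$-letter. Then $x^\sharp$ and $(x+\mathbf e_i)^\sharp$ are joined by boundedly many exchanges of stretches, inside a bounded window which contains at least two $r$-letters. Each exchange is of type (a) or (b). So $\nabla_iu$ has norm $O(H^{5/6})$ on this set.

Elsewhere, $\nabla_iu$ comes from one exchange with $g=1$. We write $D^*b=D^*(b-\mu(b))+\mu(b)F^\nu$ and use (c). It remains to treat $f_i=F^\nu$.

\smallskip
\emph{Step 3: the letter $F^\nu$.} Let $\Lambda$ be the set where the letter $i$ and each $p$-letter are farther than $2n$ from all other letters. By Step 2 and \eqref{tied}, $\nabla_iu$ has norm $O(H^{5/6})$ outside $\Lambda$.

On $\Lambda$, use \eqref{comm} with $z=x_i+1$ and with $\Phi$ the product of the other letters. In its last term, the centered part of a differentiated $p$-letter is tied to the new letter $F^{\nu'}$. Therefore, on $\Lambda$,
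\[
\nabla_iu=-\sum_{l,\nu'}\mu(\pa_{p^{\nu'}}f_l)\,\nabla_l^-u_{l,\nu'}(\cdot+\mathbf e_i)+O(H^{1/2}).
\]
Here $l$ runs over the $p$-letters, and $u_{l,\nu'}$ belongs to the word in which $f_i$ is replaced by $p^\nu$ and $f_l$ by $F^{\nu'}$. Take the scalar product with $\nabla_iu$, and extend the sums from $\Lambda$ to $\Z^n$. The error is $O(H^{11/6})$. By Plancherel's identity, the two gradients can be interchanged:
\[
\Big|\sum_x\nabla_iu(x)\,\nabla_l^-u_{l,\nu'}(x+\mathbf e_i)\Big|\le\|\nabla_lu\|\,\|\nabla_iu_{l,\nu'}\|\lesssim1 .
\]
The last bound holds because both gradients now act on $p$-letters. Thus $\|\nabla_iu\|\lesssim H^{11/12}$. \qed

\subsection{Proof of Proposition \ref{prop:BG}}
(i) A restriction of a negligible function is negligible. So we may assume that one of the $s_i$, say $s_1$, is a generator of $\cI$, and that the others are letters. Generators of degree three were treated after \eqref{trace}. Let $s_1=\overline{Ah}$ with $h$ centered, and let $G$ be the product of the other letters. When all positions are sufficiently far apart,
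\[
U\big((Ah)_{x_1}G\big)=U\big(A(h_{x_1}G)\big)-U(h_{x_1}AG).
\]
The first term is negligible by Lemma \ref{lem:basic}. Applied to a letter, $A$ gives $\pa f(r_y)\cdot(p_{y+1}-p_y)$ or $\pa f(p_y)\cdot(F(r_y)-F(r_{y-1}))$. Both have symbol zero, so the second term is negligible by \eqref{K}. Thus $u[s_1,\dots,s_n]\approx0$ on well separated points. Every point is within a bounded distance of such a point, and \eqref{move} completes the proof.

(ii) Let $\cI_1=\{(\overline{Ah})^{(1)}:h\in\cA\}$. Since $\sum_x\lr{Ah,\phi^a_x}=0$, we have $\cI_1\subset\ker\Pi$. We show that $\cI_1$ has codimension at most $2d+1$, so that $\cI_1=\ker\Pi$.

Take $h=g(p_0)r_0^\nu$, with $g$ a Hermite polynomial of degree at least two. Then $(\overline{Ah})^{(1)}=\pa_{p^\nu}g-p^\nu g$. Hence $\cI_1$ contains all Hermite polynomials of degree at least three. Next take $h=b(r_0)\cdot p_1$ with $b\in\cF^d$. This gives
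\begin{equation}\label{rel}
\operatorname{div}b-F\cdot b+\mu(b)\cdot F+\sum_{\nu,\nu'}\mu(\pa_{r^{\nu'}}b^\nu)\,(p^\nu p^{\nu'}-\delta_{\nu\nu'})\in\cI_1 .
\end{equation}
By Lemma \ref{lem:stein}, every $r$-letter is therefore congruent to a combination of the $F^\nu$ and of Hermite polynomials of degree two.

If $d\ge2$, take $b^\nu=\sum_{\nu'}(F^{\nu'}-\pa_{r^{\nu'}})\psi^{\nu\nu'}$, where $\psi$ is an antisymmetric matrix with entries in $\cF$. Then $\operatorname{div}b=F\cdot b$ and $\mu(b)=0$, and the matrix of coefficients in \eqref{rel} is $\mu(\psi\,\pa^2V)$. A symmetric matrix orthogonal to all these matrices commutes with $\pa^2V(r)$ for every $r$. Since $V$ is radial and not quadratic, it then commutes with all rank-one orthogonal projections, so it is scalar. Thus $\cI_1$ contains all traceless quadratic forms in $p$.

The quotient by $\cI_1$ is therefore spanned by the $F^\nu$, the $p^\nu$ and $|p|^2-d$, as required. It follows that each letter $f$ is congruent modulo $\cI$ to $\Pi f$ plus an element of degree two. Substituting this relation once more into the terms of degree two proves the first assertion. The second follows by symmetrization, since the reflection preserves $\cI$. \qed

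\section{Hierarchy for the normal modes}\label{sec:hier}

We state the equations for the correlations of the modes in Subsection \ref{ss:eq} and derive them in Subsection \ref{ss:der}. They are analyzed in Subsection \ref{ss:an}. Proposition \ref{key} is proved in the last subsection.

\subsection{Equations for the correlation functions}\label{ss:eq}
For a sequence of modes $\alpha=(\alpha_1,\dots,\alpha_n)$, put
\[
u_\alpha=u[\phi^{\alpha_1},\dots,\phi^{\alpha_n}],\qquad \Om_\alpha(k)=\sum_iv_{\alpha_i}k_i,\qquad W_\alpha=w+|\Om_\alpha| .
\]
Let $t^{ab}_{\alpha,i}$ be obtained from $u_\alpha$ by replacing $\phi^{\alpha_i}$ with $\phi^a\odot\phi^b$. For $i<j$, let $\alpha^{ij,e}$ be obtained from $\alpha$ by replacing $\alpha_i$ with $e$ and deleting $\alpha_j$. Likewise, $k^{ij}$ is obtained from $k$ by replacing $k_i$ with $k_{ij}$ and deleting $k_j$. We call the pair $i<j$ \emph{resonant} if $v_{\alpha_i}=v_{\alpha_j}$.

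On the fiber of a nonresonant pair, $\Om_\alpha$ is piecewise affine with nonzero slope. Hence
\begin{equation}\label{transv}
\int\frac{dq}{W_\alpha}\lesssim\log N .
\end{equation}
The same bound holds for the integral over a single $k_i$ with $v_{\alpha_i}\ne0$.

Let $X\ge1$ be a power of $N$ such that
\begin{equation}\label{X}
\int W_\alpha|\hat u_\alpha|^2\prec X\qquad\text{for every }\alpha .
\end{equation}
By Proposition \ref{prop:H1}, one possible choice is $X=N^4$. We distinguish three types of errors $\rho$ on $\Z^n$:
\begin{enumerate}
\item $\int|\hat\rho|^2/w\prec X$;
\item $\int|\hat\rho|^2/W_\alpha\prec1$;
\item $\rho$ is a sum of boundedly many negligible functions, each supported on a hyperplane $x_l=z$ with $\alpha_l=0$ and $\operatorname{dist}(z,\Gamma)\le5$.
\end{enumerate}

\begin{prop}\label{prop:eq}
Assume \eqref{X}. There are constants $G^e_{ab}$ and $g^e_{ab}$, independent of $N$, such that for every $\alpha$,
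\begin{equation}\label{hier}
\Om_\alpha\hat u_\alpha+\sum_{i:\,\alpha_i\ {\rm even}}\ \sum_{v_a=v_b}G^{\alpha_i}_{ab}\,k_i\,\hat t^{ab}_{\alpha,i}
+\sum_{i<j\ {\rm resonant}}\ \sum_{e\ {\rm even}}g^e_{\alpha_i\alpha_j}k_{ij}\,\hat u_{\alpha^{ij,e}}(k^{ij})
=\hat\rho_1+\hat\rho_2+\hat\rho_3,
\end{equation}
where $\rho_m$ is of type $m$. For every even mode $e$, there is an odd mode $a$ with $g^e_{aa}\ne0$.
\end{prop}

We call the two sums in \eqref{hier} the \emph{splitting} and the \emph{merging} terms.

\subsection{Proof of Proposition \ref{prop:eq}}\label{ss:der}
\emph{Step 1: the fluxes.} When all distances between the $x_l$ are at least $2$, put
\[
R_i(x)=U\Big(J^{\alpha_i}_{x_i}\prod_{l\ne i}\phi^{\alpha_l}_{x_l}\Big).
\]
At other points, put $R_i=u[\phi^{\alpha_1},\dots,\bar j^{\alpha_i},\dots,\phi^{\alpha_n}]$. By \eqref{linear}, \eqref{K} and Proposition \ref{prop:BG}, there are constants such that
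\[
R_i\approx v_{\alpha_i}u_\alpha+\sum_{a,b}G^{\alpha_i}_{ab}t^{ab}_{\alpha,i}\qquad\text{on }\Z^n.
\]
If $v_a\ne v_b$, then $\|t^{ab}_{\alpha,i}\|^2\prec X$ by \eqref{transv} and \eqref{X}. For odd $\alpha_i$, only such terms occur, by parity and \eqref{nonres}.

Define $\rho=\sum_i\nabla_i^-R_i$. We have $1-e^{-\mathrm ik_i}=\mathrm ik_i+O(k_i^2)$. Using Proposition \ref{prop:H1} and \eqref{trace}, we see that $\hat\rho/\mathrm i$ equals the first two terms of \eqref{hier}, up to an error of type 1.

\smallskip
\emph{Step 2: the support of $\rho$.} The function $\rho$ is negligible, by Proposition \ref{prop:H1} and \eqref{move}. Suppose that the $x_l$ are at distance at least $3$ from each other and from $\Gamma$. Then $\rho(x)=-U(\cL\prod_l\phi^{\alpha_l}_{x_l})=0$ by \eqref{cons} and Lemma \ref{lem:U}(iii). For $n=1$ we use here that $j^0_x$ is orthogonal to all letters.

Call \emph{harmless} a union of boundedly many sets of the following kinds:
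\begin{itemize}
\item $x_i-x_j$ is prescribed for a nonresonant pair;
\item such differences are prescribed for two distinct pairs, resonant or not;
\item $x_l=z$, where $\operatorname{dist}(z,\Gamma)\le5$.
\end{itemize}
A negligible function supported on a harmless set is a sum of errors of types 2 and 3. Indeed, in the three cases, the modulus of its Fourier transform is constant along a nonresonant fiber, along a two-dimensional torus parametrized by two of the wave numbers, or in $k_l$. So \eqref{transv} or \eqref{fiber} gives type 2, except in the third case with $\alpha_l=0$, which is type 3.

For a resonant pair $i<j$, let $x'$ be $x$ with $x_j$ deleted. Call $x'$ \emph{far} if its coordinates are at distance at least $6$ from each other and from $\Gamma$. The sets $S_{ij}=\{|x_i-x_j|\le2,\ x'\text{ far}\}$ are disjoint, and the rest of the support of $\rho$ lies in a harmless set.

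It remains to compute $\rho1_{S_{ij}}$. To simplify the notation, take $(i,j)=(1,2)$ and $x'=(y,x_3,\dots,x_n)$. Put
\[
\bar\rho(x')=1_{\{x'\text{ far}\}}\sum_{|s|\le2}\rho(y,y+s,x_3,\dots,x_n).
\]
The difference $\rho1_{S_{12}}-1_{\{x_1=x_2\}}\bar\rho$ is the gradient in $x_2$ of a negligible function, so it is of type 1.

\smallskip
\emph{Step 3: the contact term.} Write $\phi,J$ for $\phi^{\alpha_1},J^{\alpha_1}$, and $\phi',J'$ for $\phi^{\alpha_2},J^{\alpha_2}$. Let $P_y$ and $I_y$ be obtained by centering
\[
\phi_y\sum_{|s|\le2}\phi'_{y+s}\qquad\text{and}\qquad J_y\sum_{|s|\le1}\phi'_{y+s},
\]
respectively. Both are even by \eqref{nonres}. The exchanges which affect $\phi_y$ preserve the first sum, so the Leibniz rule holds for $\cL P_y$. It gives $\cL P_y=I_{y-1}-I_y-Y_y$, where
\[
Y_y=J_y(\phi'_{y-2}+\phi'_{y+2})-J_{y-1}(\phi'_{y+1}+\phi'_{y+2})+\phi_y(J'_{y+2}-J'_{y-3}).
\]
Let $\Phi=\prod_{l\ge3}\phi^{\alpha_l}_{x_l}$, and let $\Phi_l$ be $\Phi$ with $\phi^{\alpha_l}_{x_l}$ replaced by $J^{\alpha_l}_{x_l}$. Put
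\[
\bar R_1(x')=\sum_{|s|\le1}R_1(y,y+s,\dots),\qquad \bar R_l(x')=\sum_{|s|\le2}R_l(y,y+s,\dots)\quad(l\ge3).
\]
For far $x'$, the definition of $\rho$ gives $\bar\rho=U(Y_y\Phi)+\nabla_y^-\bar R_1+\sum_{l\ge3}\nabla_l^-\bar R_l$. Eliminating $Y_y$, we find
\begin{equation}\label{contact}
\bar\rho=-U(\cL(P_y\Phi))-\nabla_y^-\big[U(I_y\Phi)-\bar R_1\big]-\sum_{l\ge3}\nabla_l^-\big[U(P_y\Phi_l)-\bar R_l\big].
\end{equation}

The functions $\bar R_1$ and $\bar R_l$ satisfy \eqref{trace}. We apply \eqref{K} and Proposition \ref{prop:BG} to the other terms. At far points and their neighbors, the brackets in \eqref{contact} are then equal to
\[
u[\Pi\bar I,\phi^{\alpha_3},\dots,\phi^{\alpha_n}]+t_1\qquad\text{and}\qquad v_{\alpha_l}u[\Pi\bar P,\phi^{\alpha_3},\dots,\phi^{\alpha_n}]+t_l,
\]
where $t_1$ and $t_l$ are defined on $\Z^{n-1}$ and satisfy \eqref{trace}. These expressions have negligible gradients. So we may drop the restriction to far points in the gradient terms, since the change is supported on a harmless set.

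Write $\Pi\bar I=\sum_eI^e\phi^e$ and $\Pi\bar P=\sum_eP^e\phi^e$, with sums over the even modes. Define
\[
g^e_{\alpha_1\alpha_2}=I^e-v_eP^e .
\]
With $\beta=\alpha^{12,e}$ and $k'=k^{12}$, the Fourier transform of the gradient terms in \eqref{contact} is
\[
-\mathrm i\sum_e\Big(g^e_{\alpha_1\alpha_2}k_{12}+P^e\,\Om_\beta(k')+O(|k'|^2)\Big)\hat u_\beta(k')+\sum_lO(|k'|)\,\hat t_l(k').
\]
The first summand yields the merging term of \eqref{hier}. By \eqref{fiber}, a function $1_{\{x_1=x_2\}}z(x')$ is of type 1 whenever $\int w^{-1/2}|\hat z|^2\prec X$. This applies to all other summands, by \eqref{X}, \eqref{trace} and the bound $|\Om_\beta|\lesssim w^{1/2}$. It also applies to the first term of \eqref{contact}. Indeed, by Lemma \ref{lem:U}(iii), that term vanishes for $n\ge3$, and for $n=2$ its squared norm is $O(N^{-2})$. This proves \eqref{hier}.

\smallskip
\emph{Step 4: the coupling does not vanish.} For $\alpha_1=\alpha_2=a=(\nu,s)$ odd, we have
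\[
\bar P^{(1)}=(p^\nu)^2+c_\nu^2(r^\nu)^2-2,\qquad \bar I^{(1)}=sc_\nu\big((p^\nu)^2+r^\nu F^\nu-2\big).
\]
Integration by parts gives $\lr{\bar I^{(1)},\phi^0}=2sc_\nu$. Hence $g^0_{aa}\ne0$.

In case (II), take $\nu=2$ and $e=(1,s')$. Integration by parts also gives $\lr{\bar I^{(1)},r^1}=0$, so
\[
\|\phi^e\|^2g^e_{aa}=2ss'c_1c_2\eta_1+c_1^2\lr{\bar P^{(1)},\tilde r^1}.
\]
Suppose that this vanishes for both values of $s$. Then $\eta_1=0$ and $\operatorname{Cov}((r^2)^2,r^1)=0$. In the notation of Remark \ref{rem:generic}, this covariance is $(\ell/\tau)'$. When $\eta_1=0$, it equals $(c_1^{-2}-c_2^{-2})/\tau$, which is not zero. This is a contradiction. \qed

\subsection{Analysis of the hierarchy}\label{ss:an}
The first lemma expresses the decay of an even mode into two odd ones.

\begin{lem}\label{lem:Y}
Assume \eqref{X}. If $\beta_i$ is even, then $\int|k_i|^{3/2}|\hat u_\beta|^2\prec X^{3/4}$.
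\end{lem}

\begin{proof}
To simplify the notation, take $i=1$. Put $e=\beta_1$ and $M=X^{1/4}$, and fix a small constant $\delta>0$. Where $|k_1|\lesssim N^{-8/3}$ or $|k_1|\gtrsim M^{-4}$, we have $|k_1|^{3/2}\lesssim M^2w$, and Proposition \ref{prop:H1} suffices. There remain $O(\log N)$ shells $K\le|k_1|<2K$ with $N^{-8/3}\le K\le\delta M^{-4}$. The estimates below are uniform in $K$.

Put $Q=K^{1/2}/M$, so that $K^{3/4}\le Q\le\delta^{1/2}M^{-3}$. Let
\[
D=\big\{K\le|k_1|<2K,\ \ |k_l|\le Q\ (l\ge2),\ \ |\Om_\beta|\le\delta K\big\},\qquad y^2=K^{3/2}\int_D|\hat u_\beta|^2 .
\]
On the rest of the shell, $K^{3/2}\lesssim w+M^{-2}W_\beta$, so that part contributes $\prec M^2$. We must prove $y^2\prec M^3$.

Choose an odd mode $a$ with $g^e_{aa}\neq0$. We use \eqref{hier} for $\alpha=(a,a,\beta_2,\beta_3,\dots)$, at the wave numbers $(q,k_1-q,k_2,k_3,\dots)$. Call the first two slots \emph{new} and the others \emph{old}. On the set $\tilde D=\{k\in D,\ Q\le q\le2Q\}$, the weight $w$ is of order $Q^2$, and $W_\alpha\lesssim K$. We take the scalar product of \eqref{hier} with
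\[
\Psi=\operatorname{sgn}(k_1)\,\hat u_\beta(k)\,1_{\tilde D}.
\]
The norm of $\Psi$ is of order $(KM)^{-1/2}y$, and $\|k_l\Psi\|\prec Q^{1/2}$ for each old slot. The term in which the two new slots merge into $e$ has modulus $\gtrsim K\|\Psi\|^2\gtrsim y^2/M$.

The following terms have norm $\prec K^{1/2}M$ in $L^2(\tilde D)$. Each therefore contributes $\prec M^{1/2}y$.
\begin{itemize}
\item The norms of $\Om_\alpha\hat u_\alpha$, $\hat\rho_1$ and $\hat\rho_2$ are $\prec K/Q$, $QX^{1/2}$ and $K^{1/2}$, respectively.
\item Suppose that the new slots merge into an even mode $e'\ne e$. The resulting frequency $\Om_\beta+(v_{e'}-v_e)k_1$ has modulus $\gtrsim K$ on $D$. By \eqref{X}, the norm is $\prec KQ^{1/2}(X/K)^{1/2}$.
\item Suppose that a new slot merges with an old one. Along the corresponding fiber, $k_1$ varies at unit speed. So the fiber meets $\tilde D$ in a set of measure $O(K)$, and the norm is $\prec K^{1/2}$.
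\end{itemize}

Each remaining term contributes $\prec1$.
\begin{itemize}
\item Only old slots can split. By \eqref{trace}, $\hat t$ has norm $\prec Q^{-1/2}$ on $\tilde D$, and it is paired with $k_l\Psi$.
\item Suppose that two old slots $l,m$ merge. The fiber meets $\tilde D$ in a set of measure $O(Q)$, and $w\gtrsim Q^2$ at the merged point. So the merged correlation function has norm $\prec Q^{-1/2}$ on $\tilde D$. It is paired with $(k_l+k_m)\Psi$.
\item Consider a part of $\rho_3$ supported on $x_l=z$. Here $l$ is an old heat slot, and the only condition on $k_l$ in $\tilde D$ is $|k_l|\le Q$. The integral of $e^{\mathrm ik_lz}\hat u_\beta$ over all $k_l$ is the transform of $u_\beta|_{x_l=z}$. This restriction is negligible by \eqref{move}, because $\beta$ has $n\ge2$ slots and $u_\beta$ vanishes outside $[-n,N]^n$. The integral over $|k_l|>Q$ has norm $\prec Q^{-1/2}$ by Proposition \ref{prop:H1}. The range of $q$ supplies a factor $Q^{1/2}$, so $\|\int e^{\mathrm ik_lz}\Psi\,dk_l\|\prec1$.
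\end{itemize}
We conclude that $y^2/M\prec M^{1/2}y+1$. Hence $y^2\prec M^3$.
\end{proof}

\begin{lem}\label{lem:X}
If \eqref{X} holds with $X$, then it holds with $X^{7/8}$.
\end{lem}

\begin{proof}
We need to bound $\int|\Om_\alpha||\hat u_\alpha|^2$, and may assume that $\alpha$ contains a sound mode. Take the scalar product of \eqref{hier} with $\operatorname{sgn}(\Om_\alpha)\hat u_\alpha$. The errors $\rho_1$ and $\rho_2$ contribute $\prec X^{1/2}$. If $\rho_3$ is present, then $n\ge2$. The sign does not depend on the wave numbers of heat slots, so $\rho_3$ is paired only with the negligible restrictions $u_\alpha|_{x_l=z}$. It contributes $\prec1$.

Every splitting or merging term is bounded by an integral of the form
\[
\int|k_0|\,|\hat u_\beta(k')|\,m(k')\,dk',\qquad m(k')=\int|\hat u_{\beta^+}(k)|\,dq .
\]
Here $\beta$ has an even slot $e$ with wave number $k_0$, the sequence $\beta^+$ is obtained by replacing this slot with two slots of a common velocity $v$, and $q$ runs over their fiber.

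Fix a small $\delta>0$. On the set where $W_\beta(k')\ge\delta|k_0|$, we have $|k_0|\lesssim W_\beta^{1/2}w^{1/4}$. By \eqref{fiber}, $\int w^{1/2}m^2\prec1$. This set therefore contributes $\prec X^{1/2}$.

On its complement, we claim that $\int|k_0|^{1/2}m^2\prec X$. Suppose first that $v\ne v_e$. Then either $\Om_{\beta^+}-\Om_\beta=(v-v_e)k_0$, or $|k|\ge\pi/2$. So $W_{\beta^+}\gtrsim|k_0|+q^2$ on the whole fiber, and
\begin{equation}\label{half}
|k_0|^{1/2}m(k')^2\lesssim\int W_{\beta^+}|\hat u_{\beta^+}|^2\,dq .
\end{equation}
Suppose next that $v=v_e$. By \eqref{nonres}, both slots carry the even mode $e$. Let $q,q'$ be their wave numbers. Then $|q|^{3/2}+|q'|^{3/2}\gtrsim|q|^{3/2}+|k_0|^{3/2}$. So \eqref{half} holds with $|q|^{3/2}+|q'|^{3/2}$ in place of $W_{\beta^+}$, and Lemma \ref{lem:Y} gives the claim.

By the Cauchy--Schwarz inequality and Lemma \ref{lem:Y}, the complement contributes $\prec X^{3/8}X^{1/2}$.
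\end{proof}

\subsection{Proof of Proposition \ref{key}}
We start from $X=N^4$ and iterate Lemma \ref{lem:X}. This gives \eqref{X} with $X=N^\ve$ for every $\ve>0$, that is, with $X=1$. Lemma \ref{lem:Y} for $\beta=(0)$ is then the bound on $\theta$.

By Proposition \ref{prop:BG}, modulo $\cI$,
\[
\bar J^0=-\sum_\nu p^\nu\odot F^\nu\equiv-\sum_\nu c_\nu^2\,p^\nu\odot\tilde r^\nu=\frac14\sum_av_a\,\phi^a\odot\phi^a .
\]
Thus $\iota\approx\frac14\sum_av_au[\phi^a\odot\phi^a]$. For $v_a\ne0$, we have $W_{(a,a)}\gtrsim|k_0|+q^2$ on every fiber. So \eqref{half} gives the bound on $\iota$.

Finally, a correlation function with $n\ge2$ letters satisfies $\sup|u[\f]|\prec1$, by Proposition \ref{prop:H1} and \eqref{fiber}. The same holds for $u_{(a)}$ when $a$ is a sound mode, by \eqref{X} and \eqref{transv}. Apply \eqref{K} and Proposition \ref{prop:BG} to $h-\mu(h)$. Up to a uniform error $\prec1$, only the component of $\Pi\bar h$ along $\phi^0$ contributes to $U(h_x)$. This component is $h'\phi^0/\|\phi^0\|^2$, which proves the last assertion. \qed

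\appendix

\section{Existence of the linear response}\label{app:res}

\begin{proof}[Proof of Lemma \ref{lem:xi}]
We work with the variables of the finite chain. Let $\mathcal H=\sum|p_x|^2/2+\sum V_\tau(r_x)$. The space $C_c^\infty$ is a core for $L$ and $L^*$ in $L^2(\mu)$. This follows from the usual argument for kinetic Fokker--Planck operators (cf.\ \cite[Chapter 5]{HN}), with Friedrichs mollifiers and with cutoffs depending on $\mathcal H$, which commute with $A_x$ and $T_x$.

Put $\xi_\la=(\la-L^*)^{-1}B_1$ for $0<\la\le1$. This function is centered, and the integral in \eqref{GK} equals $\lr{\xi_\la,h}$. The Dirichlet form
\[
\mathcal E(g)=\frac\ga2\sum_{x=1}^{N-1}\|(T_x-1)g\|^2+\tg\|\pa_{p_1}g\|^2+\tg\|\pa_{p_N}g\|^2
\]
satisfies
\begin{equation}\label{dir}
\mathcal E(\xi_\la)\le\lr{B_1,\xi_\la}=\tg\lr{p_1,\pa_{p_1}\xi_\la},\qquad\text{hence}\quad\mathcal E(\xi_\la)\le\tg d .
\end{equation}

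We bound $\|\xi_\la\|$ by a hypocoercivity argument of the kind used in \cite{DMS}. Let $\mathsf E_x$ integrate out $p_x$, and let $\mathsf E$ integrate out all momenta. Since $\mathsf E_{x+1}=T_x\mathsf E_xT_x$,
\[
\|(1-\mathsf E_{x+1})g\|\le\|(1-\mathsf E_x)g\|+\|(T_x-1)g\|.
\]
The Gaussian Poincar\'e inequality at $x=1$ and the Efron--Stein inequality now give $\|(1-\mathsf E)\xi_\la\|\lesssim N$.

For a smooth compactly supported function $\psi$ of the stretches, put
\[
\Phi=\sum_z(F(r_z)-\pa_{r_z})\cdot\pa_{r_z}\psi,\qquad \Psi=\sum_z(p_1+\dots+p_z)\cdot\pa_{r_z}\psi .
\]
A measure $e^{-V_\tau}dr$ with $r\cdot\pa V_\tau\ge|r|$ outside a ball satisfies a Poincar\'e inequality \cite{BBCG}, and so do its products, with the same constant. Together with Bochner's identity and the lower bound on the Hessian, this gives $\|\pa\psi\|+\|\pa^2\psi\|\lesssim\|\Phi\|$. By essential self-adjointness of the weighted Laplacian, the functions $\Phi$ are dense among the centered square integrable functions of the stretches.

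Direct computation gives $L\Psi=\Phi+\Psi'$, where $\mathsf E\Psi=\mathsf E\Psi'=0$. Both $\Psi$ and $\Psi'$ are sums of polynomially many terms, each a first or second derivative of $\psi$ times a polynomial of degree at most two in the momenta. So their norms are $O(N^C\|\Phi\|)$. Since $\lr{\xi_\la,(\la-L)\Psi}=\lr{B_1,\Psi}=0$,
\[
\lr{\mathsf E\xi_\la,\Phi}=\lr{(1-\mathsf E)\xi_\la,\la\Psi-\Psi'}.
\]
Therefore $\|\xi_\la\|\lesssim N^{C+1}$, uniformly in $\la$.

A weak limit point $\xi'$ of $\xi_\la$ solves $-L^*\xi'=B_1$. Then $\xi_\la=\xi'-\la(\la-L^*)^{-1}\xi'$ converges in $L^2(\mu)$ by the mean ergodic theorem. Its limit $\xi$ satisfies \eqref{xieq}.

Apply \eqref{xieq} to $\mathcal H$, for which $L\mathcal H=-B_1-B_N$. This gives $\cJ_N=\tg d-\lr{B_1,\xi}$. The part of $\mathcal H$ with indices greater than $x$ is mapped by $L$ to $J_x^0-B_N$, so $\lr{\xi,J^0_x}=\cJ_N$. Finally, the left side of \eqref{ep} is $\mathcal E(\xi)-2\lr{B_1,\xi}+\tg d$. By \eqref{dir} and lower semicontinuity, it is at most $\tg d-\lr{B_1,\xi}=\cJ_N$.
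\end{proof}

\section{Divergence equation}

\begin{lem}\label{lem:stein}
For every $r$-letter $f$, there is $b\in\cF^d$ such that $F\cdot b-\operatorname{div}b=f$.
\end{lem}

\begin{proof}
The equation reads $-\operatorname{div}(e^{-V_\tau}b)=e^{-V_\tau}f$. Away from the origin it is solved by
\[
b(r)=r\int_1^\infty f(sr)\,e^{V_\tau(r)-V_\tau(sr)}s^{d-1}\,ds .
\]
For large $|r|$ we have $V_\tau(sr)-V_\tau(r)\ge(s-1)|r|$. So $b$ and its derivatives are polynomially bounded at infinity. Multiply $b$ by a smooth function which vanishes near the origin and equals $1$ outside a ball. The error in the equation is then smooth and compactly supported, and has integral zero. Such a function is the divergence of a smooth compactly supported vector field, which provides the required correction.
\end{proof}

\end{document}
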